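\documentclass[11pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks[1]

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ke}{\mathfrak e}
\newcommand{\sy}{\mathfrak s}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathbb T}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\textbf{A converse to Pohozaev's theorem for slightly supercritical Dirichlet problems on bounded domains}}
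\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the bounded smooth domains of $\R^n$, $n\ge5$, on which the Dirichlet problem for $-\Delta u=|u|^{p-1}u$ has a nontrivial solution for some supercritical $p$. Pohozaev's identity excludes such solutions when a conformal Killing field of positive divergence points weakly out of the domain. We prove that every other domain carries sign-changing solutions for all $p$ slightly above the critical exponent, and that their number tends to infinity as $p$ decreases to it. No assumption of topology, symmetry or smallness is made. The solutions are sums of bubble towers, whose positions are found by solving a problem in statics.
\end{abstract}

\section{Introduction}

Let $\om\subset\R^n$, $n\ge3$, be a bounded smooth domain with outer unit normal $\nu$, let $p_*=\frac{n+2}{n-2}$, and consider
\be\label{eq:main}
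\begin{cases}
-\Delta u=|u|^{p-1}u&\mbox{in }\om,\\
u=0&\mbox{on }\pa\om.
\end{cases}
\ee
Solutions lie in $C^2(\overline\om)$ and may change sign. For $1<p<p_*$ every domain carries nontrivial solutions. Pohozaev \cite{P} showed that a star-shaped domain carries none when $p>p_*$. The dilation field in his proof can be replaced by other conformal Killing fields
\[
X(x)=b+Ax+\alpha x+2(c\cdot x)x-|x|^2c,\qquad b,c\in\R^n,\quad\alpha\in\R,\quad A^T=-A;
\]
see the theory of conformally contractible domains in Reichel \cite{Re}. We call such an $X$ a \emph{Pohozaev field} for $\om$ if
\[
\dv X>0\quad\mbox{in }\om,\qquad X\cdot\nu\ge0\quad\mbox{on }\pa\om.
\]
If $\om$ has a Pohozaev field, then \eqref{eq:main} has only the zero solution for every $p>p_*$.

Much work has gone into understanding which domains escape this obstruction. Kazdan--Warner \cite{KW} solved \eqref{eq:main} on annuli. For $p=p_*$, Bahri--Coron \cite{BC} found a positive solution whenever $\om$ has nontrivial $\mathbb Z_2$-homology, and Dancer \cite{Da} and Ding \cite{Di} found solutions on certain contractible domains. Rabinowitz asked whether topology still gives solutions for $p>p_*$; see Brezis \cite{Br}. Passaseo \cite{Pa} showed that it need not when $p\ge\frac{n+1}{n-3}$. For further nonexistence results at exponents bounded away from $p_*$, see Schaaf \cite{Sch} and Clapp--Faya--Pistoia \cite{CFP}.

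For $p$ slightly above $p_*$, del Pino--Felmer--Musso \cite{DFM,DFM2} constructed multi-bubble solutions under a sign condition on the Green function, which holds near a small hole, or under symmetry assumptions. See also Pistoia--Rey \cite{PR} and Mancini--Rago--Vaira \cite{MRV}. Molle--Passaseo \cite{MP} treated a class of symmetric domains, some of which are contractible and close to star-shaped ones. All of these results give sufficient conditions. We show that the necessary condition coming from Pohozaev's identity is itself sufficient.

\begin{thm}\label{thm:main}
Let $\om\subset\R^n$, $n\ge5$, be a bounded smooth domain. The following are equivalent.
\begin{itemize}
\item[(i)] $\om$ has no Pohozaev field.
\item[(ii)] Problem \eqref{eq:main} has a nontrivial solution for some $p>p_*$.
\item[(iii)] For every integer $K\ge1$ there is $\varepsilon_K>0$ such that \eqref{eq:main} has at least $K$ sign-changing solutions for every $p\in(p_*,p_*+\varepsilon_K)$.
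\end{itemize}
\end{thm}

Condition (i) is a system of linear inequalities in finitely many unknowns. In the following cases it is easy to check.

\begin{cor}\label{cor:main}
Let $n\ge5$.
\begin{itemize}
\item[(a)] If $\om$ is symmetric in each coordinate hyperplane, then (iii) holds if and only if $x\cdot\nu<0$ somewhere on $\pa\om$.
\item[(b)] If $\om$ is not contractible, then (iii) holds.
\end{itemize}
\end{cor}

Thus, for domains as in (a), an arbitrarily small failure of star-shapedness produces solutions. We make no claim about positive solutions, about $p=p_*$ itself, or about $n=3,4$. The assumption $n\ge5$ is used in Sections \ref{sec:frame} and \ref{sec:chain}.

Our starting point is the expansion of the energy near a sum of concentrating bubbles. It goes back to \cite{BC,BLR}. Jin--Xiong--Zhou \cite{JXZ} recently used it to prove {\L}ojasiewicz--Simon inequalities for the Yamabe functional, motivated by the extinction problem for fast diffusion \cite{JX}. Its leading term is a quadratic form $\Q$ built from the Green function, which we study with coefficients of both signs.

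Our solutions concentrate at many points $\xi_i$, and near $\xi_i$ they resemble a tower of $m_i$ bubbles. They correspond to critical points of $\Q+\sum m_i\log|q_i|$, where $q_i$ is a signed charge at $\xi_i$. Since the heights $m_i$ can be chosen, the equations for the charges become inequalities. What remains is a balance of forces, in which equal signs attract, opposite signs repel, and the boundary repels.

We balance these forces with three devices. Pairs of charges near $\pa\om$ exert a normal pressure. Fine lattices of charges on tori supply an arbitrary trace-free stress. Fine chains of charges act as strings under tension. By convex duality, the only obstruction to an equilibrium of these devices is a Pohozaev field.

The gluing of radial towers follows ideas of del Pino--Dolbeault--Musso \cite{DDM} and Ge--Jing--Pacard \cite{GJP}. Arrays of bubbles on circles and tori appear in \cite{MP,DMPP}. The duality between tensions and displacements is classical in the theory of tensegrities \cite{RW}.

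Section \ref{sec:red} reduces \eqref{eq:main} to a finite-dimensional problem. Section \ref{sec:frame} constructs an equilibrium with ideal strings, and Section \ref{sec:nondeg} makes it nondegenerate. Section \ref{sec:chain} replaces the ideal strings by chains of charges. The proofs of the main results are completed in Section \ref{sec:proof}.

\section{Reduction to a finite-dimensional problem}\label{sec:red}

Let $\cc$ be the space of conformal Killing fields. Let $\ke\subset\cc$ consist of the Killing fields, for which $\alpha=0$ and $c=0$. Let $\sy\subset\ke$ consist of those tangent to $\pa\om$.

\subsection{Configurations of charges}

Write the Dirichlet Green function, up to a constant factor, as $G(x,y)=|x-y|^{2-n}-H(x,y)$. A \emph{configuration} $z=(\xi_i,q_i)_{1\le i\le k}$ consists of distinct \emph{nodes} $\xi_i\in\om$ and \emph{charges} $q_i\ne0$. We use $(\xi_i,\log|q_i|)$ as coordinates. Set
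\[
\phi=\phi_z=\sum_iq_iG(\cdot,\xi_i),\qquad
\phi_i=\phi-q_i|\cdot-\xi_i|^{2-n},\qquad
f_i=q_i\nabla\phi_i(\xi_i),
\]
\[
\Q(z)=\frac12\sum_{i,j}q_iq_jH(\xi_i,\xi_j)-\sum_{i<j}q_iq_j|\xi_i-\xi_j|^{2-n}.
\]
Then
\be\label{eq:dQ}
q_i\pa_{q_i}\Q=-q_i\phi_i(\xi_i),\qquad\nabla_{\xi_i}\Q=-f_i.
\ee
We call $f_i$ the \emph{force} at $\xi_i$. We call $z$ \emph{admissible} if $q_i\phi_i(\xi_i)>0$ for all $i$. For \emph{weights} $m\in(0,\infty)^k$, define
\[
\Psi_m(z)=\Q(z)+\sum_im_i\log|q_i|.
\]

These functions are invariant under the flows of $\sy$. Let $Y\cdot z$ be the tangent vector that moves each node with velocity $Y(\xi_i)$ and fixes the charges. A \emph{slice} is a submanifold of configurations, with nodes affinely spanning $\R^n$, whose tangent space at each $z$ is complementary to $\sy\cdot z$. A critical point of an invariant function on a slice is a critical point in all variables.

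We say that $m$ is \emph{stable} if there is a closed ball $\mathcal B$ in a slice such that $\ud(\Psi_m|_{\mathcal B})$ has no zero on $\pa\mathcal B$ and has nonzero Brouwer degree.

\begin{prop}\label{prop:red}
If some $m$ is stable, and the configurations in $\mathcal B$ have charges of both signs, then Theorem \ref{thm:main}(iii) holds.
\end{prop}

\subsection{Radial towers}

By a bubble we mean a positive radial solution $U$ of $\Delta U+U^{p_*}=0$ in $\R^n$.

\begin{lem}\label{lem:tower}
There are numbers $\sigma=\sigma(p)>0$, tending to $0$ as $p\downarrow p_*$, with the following property. Let $m\ge1$ be an integer, and let $q$ range over a compact subset of $(0,\infty)$. For $p$ close to $p_*$ there is a bounded, positive, decreasing radial solution $w=w_{m,q}$ of $\Delta w+w^p=0$ in $\R^n$, continuous in $q$, such that, uniformly in $q$ as $p\downarrow p_*$:
\begin{itemize}
\item[(i)] $w/\sigma\to qr^{2-n}+m/q$ in $C^2_{\rm loc}(0,\infty)$;
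\item[(ii)] $r^2w^{p-1}\le C$;
\item[(iii)] if $0<r_p\le1$, then a subsequence of $r_p^2w(r_p|x|)^{p-1}$ converges locally uniformly in $\R^n\setminus\{0\}$, either to $0$ or to $U^{p_*-1}$ for a bubble $U$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\alpha=\frac2{p-1}$ and $a=\frac{n-2}2$. Write the radial solution with value $1$ at the origin as $r^{-\alpha}v(\log r)$. Then
\[
v''+\beta v'-\gamma v+|v|^{p-1}v=0,\qquad\beta=n-2-2\alpha\downarrow0,\qquad\gamma=\alpha(n-2-\alpha)\to a^2.
\]
The energy $h=\frac12v'^2-\frac\gamma2v^2+\frac1{p+1}|v|^{p+1}$ satisfies $h(-\infty)=0$ and $h'=-\beta v'^2$. Hence $h<0$, which gives $0<v\le C$ and $|v'|\le\sqrt\gamma\,v$.

The function $v$ is strictly convex where it is small, and it cannot tend to $0$ at $+\infty$. So, as long as $h$ is close to $0$, the orbit repeatedly follows the homoclinic solution $v_0$ of the limit equation, with one minimum between consecutive loops. On a monotone arc in $\{v<\delta\}$ we have $\int v'^2\le C\delta^2$. Each loop therefore lowers $h$ by $\beta(I+o(1))$, where $I=\int_\R v_0'^2$.

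At the $m$-th local minimum $t_m$ we get $h=-m\beta(I+o(1))$. With $\sigma^2=\beta I/(2a^2)$, it follows that
\[
v(t_m+t)/\sigma\to2\sqrt m\,\cosh at\qquad\mbox{in }C^2_{\rm loc}(\R).
\]
Take $w(r)=r^{-\alpha}v(\log r+t_m-t_q)$, where $e^{at_q}=q/\sqrt m$. This gives (i) and (ii), and $w$ decreases because it is superharmonic. Finally, $h\to0$ uniformly on $(-\infty,t_m+C]$. So every limit of translates of $v$ from this interval is $0$ or a translate of $v_0$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Stability is an open condition on $m$. Moreover, $\Psi_{Mm}(\xi,\sqrt Mq)-M\Psi_m(\xi,q)$ is constant. We may thus assume that the $m_i$ are integers.

For $z\in\mathcal B$, let $\chi_i=\chi(|x-\xi_i|)$ be cutoffs equal to $1$ near $\xi_i$, with small disjoint supports in $\om$. Set
\[
W=\sum_i\sgn(q_i)\chi_i\,w_{m_i,|q_i|}(|x-\xi_i|),\qquad F(t)=|t|^{p-1}t,\qquad V=F'(W).
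\]
With $d(x)=\min_i|x-\xi_i|$, define $\|\psi\|=\sup d^{-3/2}|\psi|$ and $\|g\|_*=\sup d^{1/2}|g|$. We look for $u=W+\sigma\psi$, vanishing on $\pa\om$, and affine functions $\lambda_i$ such that
\be\label{eq:aux}
\Delta u+F(u)+\sigma\sum_i\Delta(\chi_i\lambda_i)=0.
\ee

\step{Step 1. The linear problem.}
Let $\mathcal L(\psi,\lambda)=\Delta\psi+V\psi+\sum_i\Delta(\chi_i\lambda_i)$. We claim that, for $p$ close to $p_*$, the equation $\mathcal L(\psi,\lambda)=g$ with $\psi|_{\pa\om}=0$ is uniquely solvable, and
\be\label{eq:lin}
\|\psi\|+|\lambda|\le C\|g\|_*.
\ee
This is true with $V$ replaced by $0$. Indeed, the Dirichlet solution of $\Delta\tilde\psi=g$ differs from its first-order Taylor polynomial $\lambda_i$ at $\xi_i$ by $O(\|g\|_*d^{3/2})$. For fixed $p$ the term $V\psi$ is a compact perturbation, so it suffices to prove \eqref{eq:lin}.

Suppose that $\|\psi\|+|\lambda|=1$ and $\|g\|_*\to0$ along a sequence $p\downarrow p_*$. Then $\|V\psi\|_*\ge c$. Since $d^2V\le C$, there are points $x_p$ at which both $d^2V\ge c$ and $d^{-3/2}|\psi|\ge c$. By Lemma \ref{lem:tower}(i), $d(x_p)\to0$. Rescale by $d(x_p)$ about the nearest node and use Lemma \ref{lem:tower}(iii). We obtain a nonzero solution of
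\[
\Delta\psi+p_*U^{p_*-1}\psi=0,\qquad|\psi|\le|x|^{3/2}\quad\mbox{in }\R^n.
\]
Its spherical modes of degree $0$ and $1$ vanish, by the bound at the origin. A mode of degree at least $2$ grows more slowly than $r^2$, so it decays. It then vanishes, because the finite-energy kernel of this operator consists of modes of degree $0$ and $1$ \cite{BE}. This contradiction proves the claim.

\step{Step 2. The nonlinear problem.}
The function $(\Delta W+F(W))/\sigma$ is bounded and vanishes near the nodes. For each fixed $R$,
\[
\sup_{\|\psi\|\le R}\ \sup_\om\,d^2|F'(W+\sigma\psi)-V|\to0.
\]
Indeed, on $\{d\le\delta\}$ we have $|W|\ge c\sigma$, so this quantity is at most $CR\delta^{3/2}$. On $\{d\ge\delta\}$ it is $O(\sigma^{p-1})$.

The contraction principle now gives a unique solution of \eqref{eq:aux} with $\|\psi\|+|\lambda|\le R$, for a large fixed $R$. By uniqueness and elliptic compactness, $\lambda$ is continuous in $z$.

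Let $p\downarrow p_*$ along a sequence with $z$ convergent. Every limit of $u/\sigma+\sum\chi_i\lambda_i$ is harmonic off the nodes and vanishes on $\pa\om$. Near $\xi_i$ it equals $q_i|x-\xi_i|^{2-n}+m_i/q_i+\lambda_i+O(d^{3/2})$. The limit is therefore $\phi_z$, and $\lambda_i$ tends to the first-order Taylor polynomial of $\phi_i-m_i/q_i$ at $\xi_i$. By \eqref{eq:dQ},
\[
\Lambda_p(z):=-\sum_iq_i\big(\lambda_i(\xi_i)\,\ud\log|q_i|+\nabla\lambda_i\cdot\ud\xi_i\big)\longrightarrow\ud\Psi_m(z)
\]
uniformly on $\mathcal B$.

\step{Step 3. Removing the multipliers.}
By the degree assumption, there is $z_p\in\mathcal B$ at which $\Lambda_p$ vanishes on the tangent space of the slice. Limit points of $z_p$ are critical for $\Psi_m$. Hence $\lambda\to0$, and $u/\sigma-\phi_{z_p}\to0$ in $C^1$ away from the nodes.

For $Y\in\sy$ we have $\int_\om(\Delta u+F(u))\,Y\cdot\nabla u=0$. Thus \eqref{eq:aux} yields
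\[
0=\sum_i\int_\om\Delta(\chi_i\lambda_i)\,Y\cdot\nabla\frac u\sigma
=c_n\sum_iq_iY(\xi_i)\cdot\nabla\lambda_i+o(|\lambda|\,|Y|),\qquad c_n\ne0.
\]
So $\Lambda_p(z_p)$ is $o(|\lambda|)$ on the unit vectors of $\sy\cdot z_p$, and it is zero on a uniformly complementary subspace. Since $|\Lambda_p|$ is comparable to $|\lambda|$, we conclude that $\lambda=0$. Then $u$ is a bounded, hence classical, solution of \eqref{eq:main}, and it changes sign.

Finally, apply this construction to $Mm$ for integers $M\ge1$. The limit points of $\|\pa_\nu u\|_{L^2(\pa\om)}/\sigma$ lie in $[c\sqrt M,C\sqrt M]$, with $c,C>0$ independent of $M$. Widely separated values of $M$ thus give distinct solutions.
\end{proof}

\section{Construction of a frame}\label{sec:frame}

An \emph{edge} of a configuration is a pair $e=\{i,j\}$ with $q_iq_j>0$ and $[\xi_i,\xi_j]\subset\om$. Put $L_e=|\xi_i-\xi_j|$. A \emph{frame} consists of a configuration $z$, a set of edges, weights $m_i>0$ and \emph{tensions} $T_e>0$, such that $z$ is a critical point of
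\be\label{eq:E}
\E=\Q+\sum_im_i\log|q_i|+\sum_eT_e\log L_e.
\ee
We also require that some $n+1$ positive nodes span a nondegenerate closed simplex in $\om$, and that some node is negative. By \eqref{eq:dQ}, criticality means that $m_i=q_i\phi_i(\xi_i)$ and
\be\label{eq:balance}
\sum_if_i\cdot v_i=\sum_{e=\{i,j\}}T_eL_e^{-2}(v_i-v_j)\cdot(\xi_i-\xi_j)\qquad\mbox{for all }v_i\in\R^n.
\ee
A frame is \emph{regular} if, with the nodes held fixed, the map $(q,m,T)\mapsto\ud\E(z)$ is a submersion into the annihilator of $\sy\cdot z$.

\begin{prop}\label{prop:frame}
If $n\ge5$ and $\om$ has no Pohozaev field, then there is a regular frame.
\end{prop}

\subsection{Building blocks}

A \emph{load} is a pair $\ell=(\ell^+,\ell^-)$ of $\R^n$-valued measures. It acts on pairs $v=(v^+,v^-)$ of vector fields by $\ell(v)=\int v^+\cdot\ud\ell^++\int v^-\cdot\ud\ell^-$. We abbreviate $\ell(X,X)$ to $\ell(X)$, and we call the elements of $\ke\times\ke$ \emph{rigid}. The load of a configuration is
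\[
f_z(v)=\sum_if_i\cdot v^{\sgn q_i}(\xi_i).
\]
By invariance, $f_z(Y)=0$ for $Y\in\sy$.

A \emph{cluster} is a configuration in $\R^n$ whose potentials and forces are computed with $H=0$. A family of clusters is \emph{invisible} if
\[
\sum_i|q_i|\to0,\qquad\min_i\ \sgn(q_i)\phi_i(\xi_i)\to+\infty.
\]
We shall use the following consequence of this definition. Add finitely many invisible families to an admissible configuration. Suppose that they converge to disjoint compact subsets of $\om$ which avoid its nodes. Then the union is eventually admissible. Its load is the sum of the individual loads, up to an error whose total variation tends to $0$.

The simplest invisible family consists of two equal charges $\pm r^{n-5/2}$ at distance $r\to0$. Its forces are $O(r^{n-4})$. We call it \emph{dust}.

\begin{lem}[Anchors]\label{lem:anchor}
There is an admissible cluster on the half-line $\{-te_1:t\ge0\}$ with a positive charge at $t=0$, a negative charge at $t=1$, and all other charges at $t>1$, such that the forces at the first two nodes are positive multiples of $e_1$.
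\end{lem}

\begin{proof}
The functions $t^{2-n}$, $t^{1-n}$, $(t-1)^{2-n}$, $(t-1)^{1-n}$ are linearly independent on $t>1$. So there are finitely many charges in $t>1$ whose potential $\phi$ satisfies $\phi,\pa_1\phi>0$ at $0$ and $\phi,\pa_1\phi<0$ at $-e_1$. Split each of them into two equal charges, very close together on the axis. Then add very small charges of the required signs at $0$ and $-e_1$.
\end{proof}

Let $P',P''$ be orthogonal two-dimensional subspaces of $\R^n$, and let $w\perp P'\oplus P''$. Put
\[
\T=\{x=x'+x'':\ x'\in P',\ x''\in P'',\ |x'|=R_1,\ |x''|=R_2\}.
\]
For $y\in\R^n$ and $\eta\ge0$, define the load
\be\label{eq:torus}
\ell_y(v)=\frac1{|\T|}\int_\T\Big\{\frac{v^++v^-}2(y+x)\cdot\Big(\frac{x'}{R_1^2}-(1+\eta)\frac{x''}{R_2^2}\Big)+(v^+-v^-)(y+x)\cdot w\Big\}.
\ee
For $Y\in\ke$ we have $\ell_y(Y)=0$ and $\ell_y(Y,-Y)=2w\cdot Y(y)$. If $\eta=0$, then $\ell_y(X)=0$ for all $X\in\cc$.

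\begin{lem}[Tori]\label{lem:torus}
Let $n\ge5$. There is $\beta_0>0$, and for $\beta$ slightly larger than $\beta_0$ there are numbers $\eta(\beta)$ tending to $0$ as $\beta\downarrow\beta_0$, with the following property. If $R_1=\beta R_2$ and $\eta=\eta(\beta)$, then $\ell_y$ is the weak limit of the loads of an invisible family of clusters. These clusters have $N^2$ nodes, which become equidistributed on $y+\T$, and forces of size $O(N^{-2})$.
\end{lem}

\begin{proof}
Take $y=0$ and identify $P'$ and $P''$ with $\mathbb C$. Let $N$ be even and $\zeta\perp P'\oplus P''$. Put the charge $(-1)^jN^{-n/2}$ at
\[
\big(R_1e^{2\pi ij/N},\ R_2e^{2\pi il/N},\ (-1)^jN^{-2}\zeta\big),\qquad j,l\in\mathbb Z/N\mathbb Z.
\]
Up to a change of sign, the symmetries of this cluster act transitively on its nodes. Since $n\ge5$, the series
\[
\mathcal U(R_1,R_2)=(2\pi)^{2-n}\sum_{(j,l)\in\mathbb Z^2\setminus\{0\}}(-1)^j(R_1^2j^2+R_2^2l^2)^{\frac{2-n}2}
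\]
converges absolutely. By symmetry and dominated convergence, at every node
\[
N^2q_i\phi_i(\xi_i)=\mathcal U+o(1),\qquad
N^2f_i=\frac12\pa_1\mathcal U\,\frac{x'}{R_1}+\frac12\pa_2\mathcal U\,\frac{x''}{R_2}+c\,\sgn(q_i)\,\zeta+o(1),
\]
where $c=c(R_1,R_2)>0$. The total absolute charge is $N^{2-n/2}$, and $\sgn(q_i)\phi_i(\xi_i)=N^{n/2-2}(\mathcal U+o(1))$. So the family is invisible when $\mathcal U>0$.

The function $\beta\mapsto\mathcal U(\beta,1)$ is analytic. It is positive for large $\beta$, where the terms with $j=0$ dominate. It tends to $-\infty$ as $\beta\to0$: the terms with $l=0$ do so, while for $l\ne0$ the alternating sum over $j$ is $O(|l|^{2-n})$. Let $\beta_0$ be its largest zero. For $\beta$ slightly above $\beta_0$ we have $\mathcal U>0$ and $\pa_1\mathcal U>0$, and
\[
\eta(\beta):=\frac{(n-2)\,\mathcal U}{R_1\pa_1\mathcal U}\to0\qquad\mbox{as }\beta\downarrow\beta_0.
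\]
By homogeneity, $R_2\pa_2\mathcal U=-(1+\eta)R_1\pa_1\mathcal U$. Multiplying all charges by a constant and choosing $\zeta$ suitably gives \eqref{eq:torus}.
\end{proof}

Let $D\Subset\om$ be open and connected. An \emph{averaged torus} in $D$ is a load $\int\chi(y)\ell_y\,\ud y$, where $0\le\chi\in C_c^\infty(\R^n)$ and $\operatorname{supp}\chi+\T\subset D$. It has a smooth density. We call it \emph{ideal} if $R_1=\beta_0R_2$ and $\eta=0$.

\begin{lem}\label{lem:HB}
Let $\ell$ be a load with density in $L^1(D)$, and suppose that $\ell(X)=0$ for all $X\in\cc$. Then $\ell$ is an $L^1$ limit of finite sums of ideal averaged tori in $D$.
\end{lem}

\begin{proof}
These sums form a convex cone. By the Hahn--Banach theorem, it suffices to show the following: a pair $v\in L^\infty(D)$ on which all ideal averaged tori are nonnegative equals $(X,X)$ for some $X\in\cc$.

After mollifying $v$ on a slightly smaller domain, we may assume that it is smooth, so that $\ell_y(v)\ge0$ for small tori. Put $\bar v=\frac12(v^++v^-)$. Shrinking the torus gives
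\[
\tfrac12\big(\operatorname{tr}_{P'}\nabla\bar v-\operatorname{tr}_{P''}\nabla\bar v\big)+w\cdot(v^+-v^-)\ge0.
\]
Since $n\ge5$, any vector can occur as $w$. Hence $v^+=v^-$. Interchanging $P'$ and $P''$ shows that the two traces always agree, so the symmetric part of $\nabla\bar v$ is a multiple of the identity. By Liouville's theorem and connectedness, $\bar v\in\cc$.
\end{proof}

\subsection{Balancing the forces}

\begin{proof}[Proof of Proposition \ref{prop:frame}]
We choose the parts of the frame one after another.

\step{Step 1. Contact with the boundary.}
Consider the convex cone in $\cc^*$ generated by the functionals $X\mapsto(X\cdot\nu)(b)$ for $b\in\pa\om$, and $X\mapsto\dv X(y)$ for $y\in\om$. Let $X$ lie in the dual cone. Its divergence is affine and nonnegative in $\om$. There is no Pohozaev field, so $\dv X\equiv0$. The divergence theorem then gives $X\in\sy$.

The cone is therefore dense in the annihilator of $\sy$, and being convex it equals this annihilator. Hence there are finitely many distinct points $b_\alpha\in\pa\om$, points $y_\beta\in\om$, and numbers $\sigma_\alpha,t_\beta>0$ such that
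\be\label{eq:moment}
-\sum_\alpha\sigma_\alpha(X\cdot\nu)(b_\alpha)=\sum_\beta t_\beta\dv X(y_\beta)\qquad\mbox{for all }X\in\cc.
\ee
We may arrange that the $y_\beta$ affinely span $\R^n$, and that the functionals $(X\cdot\nu)(b_\alpha)$ span $(\ke/\sy)^*$.

Put the charge $A_\alpha d^{(n-1)/2}$ at each of the two points $b_\alpha-d\nu$ and $b_\alpha-2d\nu$. After rescaling by $d$, the function $H$ converges in $C^1_{\rm loc}$ to its half-space counterpart $|x-\bar y|^{2-n}$, where $\bar y$ is the reflection of $y$. Since $1>2^{2-n}+3^{2-n}$, this configuration is admissible for small $d$. Its forces stay bounded, and
\[
f_z(X)\to-c_n\sum_\alpha A_\alpha^2(X\cdot\nu)(b_\alpha)\qquad\mbox{as }d\to0,\quad\mbox{with }c_n>0.
\]
Take $c_nA_\alpha^2$ close to $\sigma_\alpha$, and fix $d$ small.

\step{Step 2. Anchors.}
Choose finitely many closed simplices $\Delta_\mu^+\subset\om$, with centroids $c_\mu$, whose interiors have a connected union containing the $y_\beta$ and the nodes of Step 1. Take their vertices distinct from each other and from those nodes.

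At each vertex $a$ of $\Delta_\mu^+$ insert a copy of the cluster of Lemma \ref{lem:anchor}. Its nodes are placed at $a-t\rho(a-c_\mu)$, and its charges are multiplied by $\rho^{(n-1)/2}$. As $\rho\to0$ these families are invisible. Their internal forces do not depend on $\rho$ and add up to zero, so their loads tend to $0$ on $\cc$.

The nodes with $t=0$ are the vertices of $\Delta_\mu^+$. Those with $t=1$ are the vertices of the smaller simplex $\Delta_\mu^-=c_\mu+(1-\rho)(\Delta_\mu^+-c_\mu)$. We call both kinds \emph{anchors}. For small $\rho$, the union $D_0$ of the interiors of the $\Delta_\mu^-$ is connected, and it contains the $y_\beta$ and all other nodes.

Call the resulting configuration $z^0$. The map $A\mapsto f_{z^0}|_\ke\in(\ke/\sy)^*$ is a polynomial of degree two. By \eqref{eq:moment}, it is close to a map with a regular zero. We can therefore adjust $A$ slightly so that
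\be\label{eq:rigid0}
f_{z^0}(Y)=0\quad\mbox{for all }Y\in\ke,\qquad A\mapsto f_{z^0}|_\ke\mbox{ is a submersion}.
\ee

\step{Step 3. Spreading the point forces.}
Define
\[
W(v)=\sum_{\mu,\pm}\ \sum_{a\text{ vertex of }\Delta_\mu^\pm}(a-c_\mu)\cdot v^\pm(a).
\]
This load vanishes on rigid pairs. Let $\tau>0$ be small, and let $\tilde f_i$ be the point forces of $f_{z^0}-\tau W$. At an anchor $a$, the force $\tilde f_i$ is close to a positive multiple of $a-c_\mu$. Every other node is interior to some $\Delta_\mu^-$. In both cases we can write
\[
\tilde f_i=\int(\xi_i-y)\,\varrho_i(y)\,\ud y,\qquad0\le\varrho_i\in C_c^\infty(\operatorname{int}\Delta_\mu^-),
\]
with $\varrho_i$ supported within distance $C\rho$ of $\xi_i$, and with $\int|\xi_i-y|\varrho_i\le C|\tilde f_i|$. Here $\mu$ is such that $\xi_i\in\Delta_\mu^{\sgn q_i}$.

Let $g$ be the load obtained by replacing each $\tilde f_i$ by the density $(\xi_i-y)\varrho_i(y)$. Then
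\be\label{eq:spread}
f_{z^0}(v)-\tau W(v)-g(v)=\sum_i\int\big(v^{\sgn q_i}(\xi_i)-v^{\sgn q_i}(y)\big)\cdot(\xi_i-y)\,\varrho_i(y)\,\ud y.
\ee
In particular, $g=f_{z^0}$ on rigid pairs. So $g|_\cc$ vanishes on $\ke$. If $d$, $\rho$ and $\tau$ were chosen small, in this order, then $g|_\cc$ is also close to the right side of \eqref{eq:moment}. Since the $y_\beta$ affinely span $\R^n$, it follows that $g(X)=\sum t'_\beta\dv X(y_\beta)$ with all $t_\beta'>0$.

Because $\dv X$ is affine, there is $0\le t\in C_c^\infty(D_0)$ such that
\[
g(X)=\mathcal T(X)\quad\mbox{for all }X\in\cc,\qquad\mbox{where }\ \mathcal T(v)=-\frac12\int\nabla t\cdot(v^++v^-).
\]
Fix a connected open set $D\Subset D_0$ containing the supports of $g$ and $t$ and all nodes other than anchors. We also require that $D$ meet $\operatorname{int}\Delta^-_\mu\cap\operatorname{int}\Delta^-_{\mu'}$ whenever this set is nonempty.

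\step{Step 4. Tori and dust.}
Fix ideal averaged tori $\ell_1,\dots,\ell_r$ in $D$ such that the functionals $Y\mapsto\ell_j(Y,-Y)$ span $\ke^*$ and add up to zero. Let $\delta>0$ be small; it is specified in Step 5. By Lemma \ref{lem:HB}, there are further ideal averaged tori $\ell_{r+1},\dots,\ell_{r'}$ such that
\[
\Big\|g+\sum_{j\le r'}\ell_j-\mathcal T\Big\|_{L^1}<\delta.
\]
This inequality persists if in each $\ell_j$ we replace $\beta_0$ by a slightly larger $\beta$ and take $\eta=\eta(\beta)$. Next multiply $\ell_1,\dots,\ell_r$ by factors $B_j^2=1+O(\delta)$, chosen so that the sum $\ell$ of all the tori satisfies $(g+\ell)(Y,-Y)=0$ for $Y\in\ke$. With $C_2$ independent of $\delta$, we now have
\be\label{eq:approx}
\|g+\ell-\mathcal T\|_{L^1}\le C_2\delta,\qquad f_{z^0}+\ell=0\quad\mbox{on rigid pairs}.
\ee

Replace each integral $\int\chi(y)\ell_y\,\ud y$ by Riemann sums whose mesh tends to $0$. Since $n\ge5$, we may shift the sample points slightly so that the tori are disjoint and avoid the nodes of $z^0$. Realize each torus by Lemma \ref{lem:torus}, with charges multiplied by the square root of its coefficient and with $N$ very large. Add dust of both signs, increasingly dense in $D$.

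This gives a sequence of admissible configurations $z^l$. The forces at the nodes of $z^0$ converge to those of $z^0$. The load on the remaining nodes converges weakly to $\ell$, and its total variation is dominated by measures that converge weakly to an absolutely continuous measure.

Regard $A$ and $B$ as variables. They multiply certain groups of charges. The restriction of $f_{z^l}$ to rigid pairs is a polynomial of degree two in $(A,B)$, with values in
\[
\mathcal R=\{\alpha\in(\ke\times\ke)^*:\ \alpha(Y,Y)=0\mbox{ for }Y\in\sy\}.
\]
It converges to the restriction of $f_{z^0}+\ell$. This limit has a regular zero, by \eqref{eq:rigid0}, \eqref{eq:approx} and the choice of $\ell_1,\dots,\ell_r$. So, after changing $(A,B)$ by $o(1)$,
\be\label{eq:rigid}
f_{z^l}=0\mbox{ on rigid pairs},\qquad(A,B)\mapsto f_{z^l}|_{\ke\times\ke}\in\mathcal R\mbox{ is a submersion}.
\ee

\step{Step 5. Positivity of the work.}
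Join two nodes of $z^l$ of sign $\pm$ by an edge whenever they lie in a common simplex $\Delta_\mu^\pm$. Call a displacement $v=(v_i)$ of the nodes \emph{expansive} if $(v_i-v_j)\cdot(\xi_i-\xi_j)\ge0$ for every edge. We first show that, for large $l$ and expansive $v$, there is a rigid pair $(Y^+,Y^-)$ with
\be\label{eq:korn}
|v_i-Y^{\sgn q_i}(\xi_i)|\le C_1W(v)\qquad\mbox{at every node},
\ee
where $C_1$ depends only on the simplices and $D$.

The contribution of a simplex $\Delta$ with vertices $a_j$ to $W(v)$ is
\[
\frac1{n+1}\sum_{j<j'}\big(v(a_j)-v(a_{j'})\big)\cdot(a_j-a_{j'}),
\]
a sum of nonnegative terms. So on these vertices $v$ lies within $CW(v)$ of some $Y_\Delta\in\ke$. For a node $x\in\operatorname{int}\Delta$ of the same sign, expansiveness gives $(v-Y_\Delta)(x)\cdot(a_j-x)\le CW(v)$ for every $j$. Therefore
\[
|(v-Y_\Delta)(x)|\le CW(v)/\operatorname{dist}(x,\pa\Delta).
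\]
The dust in the overlaps shows that the fields $Y_\Delta$ of each sign differ by at most $CW(v)$. This proves \eqref{eq:korn}.

Fix $\delta$ so that $C_1C_2\delta<\tau/4$. We claim that, for large $l$,
\be\label{eq:work}
f_{z^l}(v)\ge\tfrac\tau2W(v)\qquad\mbox{for every expansive }v.
\ee
Otherwise, by \eqref{eq:rigid} and \eqref{eq:korn}, along a subsequence there are expansive $v^l$ with $W(v^l)=1$, $|v^l|\le C_1$ and $f_{z^l}(v^l)<\tau/2$. We may assume that their values at the nodes of $z^0$ converge. We may also assume that their graphs over the nodes of sign $\pm$ converge in the Hausdorff sense to sets $\Gamma^\pm$.

The set $\Gamma^\pm$ is monotone over each $\Delta_\mu^\pm$, and it has a nonempty fibre over every point of $D$. A monotone set is single-valued almost everywhere \cite{AA}. So $\Gamma^\pm$ defines a locally monotone field $v^\pm$ almost everywhere in $D$.

Lift the loads of the tori and the dust to the graphs of $v^l$. Any weak limit is carried by $\Gamma^\pm$, and the projection of its total variation is absolutely continuous. It is thus the lift of $\ell^\pm$ to the graph of $v^\pm$. Hence $f_{z^l}(v^l)\to f_{z^0}(v)+\ell(v)$, where $v$ is given its limiting values at the nodes of $z^0$.

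The right side of \eqref{eq:spread} is nonnegative by monotonicity. Also $\mathcal T(v)\ge0$, since a monotone field has nonnegative distributional divergence. By \eqref{eq:approx},
\[
f_{z^0}(v)+\ell(v)\ge\tau+(g+\ell)(v)\ge\tau+\mathcal T(v)-C_1C_2\delta>\tau/2.
\]
This contradiction proves \eqref{eq:work}.

\step{Step 6. The tensions.}
Fix a large $l$. By \eqref{eq:korn}, a displacement that preserves all edge lengths to first order is rigid, so $f_{z^l}$ vanishes on it. By \eqref{eq:korn} and \eqref{eq:work}, $f_{z^l}$ is positive on every other expansive displacement. It therefore lies in the relative interior of the cone generated by the functionals $\ud L_e$. This gives \eqref{eq:balance} with all $T_e>0$. Put $m_i=q_i\phi_i(\xi_i)>0$. We have obtained a frame.

Varying $m$ changes the charge components of $\ud\E$ arbitrarily. Varying $T$ changes the node components by an arbitrary covector that annihilates rigid displacements. The remaining directions are supplied by the charges, according to \eqref{eq:rigid}. So the frame is regular.
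\end{proof}

\section{Selection of a nondegenerate frame}\label{sec:nondeg}

A frame is \emph{nondegenerate} if the kernel of the Hessian of $\E$ is $\sy\cdot z$.

\begin{prop}\label{prop:nondeg}
If there is a regular frame, then there is a nondegenerate frame in which no four nodes are coplanar.
\end{prop}

\begin{proof}
Among regular frames, choose one for which the kernel of the Hessian has least dimension. Call its configuration $z_0$. We work on the affine slice through $z_0$ on which the nodes move orthogonally to $\sy\cdot z_0$ and the charges are free. Suppose that the Hessian on this slice has a null vector $w\ne0$. We shall lower the nullity by adding nodes. Let $\xi_0,\dots,\xi_n$ be positive nodes spanning a simplex in $\om$.

\step{Step 1. Test nodes.}
For $\theta=(\mu,\nu_0,\dots,\nu_n)$, consider the function
\be\label{eq:test}
y\longmapsto-\mu\log\phi_z(y)+\sum_{j=0}^n\nu_j\log|y-\xi_j|.
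\ee
Take first $\nu_a=\lambda$ and $\nu_b=1-\lambda$, with all other entries zero and $\lambda>0$ small. Then $y=(1-\lambda)\xi_a+\lambda\xi_b$ is a nondegenerate critical point: it is a maximum along the segment and a minimum across it. Moreover $\phi_z(y)>0$, because $y$ is near a positive pole.

For $\theta$ near any of these parameters and $z$ near $z_0$, we thus have a smooth critical point $y_\theta(z)$, with critical value $\ell_\theta(z)$. The map $(\nu_j)\mapsto y_\theta$ is a submersion, since the vectors $y_\theta-\xi_j$ span $\R^n$.

Let $J$ be the span of the $2$-jets at $z_0$ of the functions $\log|q_i|$, $\log L_e$ and $\ell_\theta$, where $\theta$ is as above and has positive entries. Since $J$ is finite-dimensional, it contains the jets of the $\theta$-derivatives of $\ell_\theta$, also when some entries are zero. So it contains the jets of
\be\label{eq:jets}
\log|y_\theta(z)-\xi_c|\quad(0\le c\le n),\qquad\log\phi_z(y_\theta(z)).
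\ee

\step{Step 2. Some $\ell\in J$ satisfies $\ud\ell=0$ and $\nabla^2\ell(w,w)\ne0$.}
If not, the functional $\ell\mapsto\nabla^2\ell(w,w)$ factors through $\ud\ell$. Then there is a curve $z(t)=z_0+tw+\frac12t^2w'$ along which every element of $J$ has zero second derivative at $t=0$. Dots will denote $t$-derivatives at $0$.

For distinct $a,b,c$, put $P=|\xi_c-(1-\lambda)\xi_a-\lambda\xi_b|^2$. By \eqref{eq:jets}, $P\ddot P=\dot P^2$ for small $\lambda>0$, and hence identically in $\lambda$. The quadratic polynomial $P$ has two distinct complex roots. So $\dot P=2\alpha P$ and $\ddot P=4\alpha^2P$ for a constant $\alpha$. It follows that all sides of the simplex are multiplied by the same factor $e^{\alpha t}+O(t^3)$. There is therefore a smooth family of similarities $S_t$, with $S_0=\mathrm{id}$, such that $\xi_j(t)=S_t\xi_j+O(t^3)$ for $0\le j\le n$.

When $\mu=0$, we get $y_\theta(z(t))=S_ty_\theta(z_0)+O(t^3)$, and the points $y_\theta(z_0)$ fill an open set. On this set, \eqref{eq:jets} shows that the harmonic functions $\psi=\phi_{z(t)}\circ S_t$ satisfy $\psi\ddot\psi=\dot\psi^2$. Put $h=\dot\psi/\psi$. Then $\psi$, $\psi h$ and $\psi h^2$ are harmonic, and so
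\[
2\psi|\nabla h|^2=\Delta(\psi h^2)-2h\Delta(\psi h)+h^2\Delta\psi=0.
\]
Thus $h$ is locally constant. With $Y=\dot S$, unique continuation gives
\[
\dot\phi+Y\cdot\nabla\phi=h\phi\qquad\mbox{in }\om\mbox{ away from the nodes}.
\]
On $\pa\om$ this reads $(Y\cdot\nu)\pa_\nu\phi=0$. By unique continuation again, $\pa_\nu\phi\ne0$ on a dense subset of $\pa\om$. So $Y\cdot\nu=0$. The constant $\dv Y$ then vanishes, and $Y\in\sy$.

Comparing singularities at the nodes gives $\dot\xi_i=Y(\xi_i)$ and $\dot q_i=hq_i$ for all $i$. As $w$ is tangent to the slice, $Y=0$. Hence $w$ is an overall scaling of the charges, with $h\ne0$. But then
\[
\nabla^2\E(w,w)=4h^2\Q=-2h^2\sum_im_i\ne0,
\]
a contradiction.

\step{Step 3. Lowering the nullity.}
Choose finitely many $\theta$ with positive entries and distinct points $y_\theta(z_0)$, such that the $\ell_\theta$, $\log|q_i|$ and $\log L_e$ span $J$. For each of them add a node $y$ with charge $\eta_\theta\tilde q$ and weight $\eta_\theta\mu$. Join it to $\xi_j$ with tension $\eta_\theta\nu_j$, for $0\le j\le n$. Up to a constant, this adds to $\E$ the terms
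\[
\eta_\theta\Big\{-\tilde q\,\phi_z(y)+\mu\log\tilde q+\sum_j\nu_j\log|y-\xi_j|\Big\},
\]
together with the interactions among the new nodes, which are quadratic in $\eta$.

Eliminating $\tilde q$ from the braces gives \eqref{eq:test}, up to a constant. Divide the equations for each new node by its $\eta_\theta$ and apply the implicit function theorem. This eliminates the new variables, and leaves a smooth function
\[
\E_\eta(z)=\E(z)+\sum_\theta\eta_\theta\ell_\theta(z)+O(|\eta|^2),
\]
defined for small $\eta$ of any sign.

By regularity, the solutions $(z,m,T,\eta)$ of $\ud\E_\eta(z)=0$ on the slice form a manifold, whose projection to $\eta$ is a submersion. Consider the derivative of $\nabla^2\E_\eta(w,w)$ along this manifold at the base point. It is a linear functional on the tangent space. By Step 2 it is nonzero, already on a vector with $\dot z=0$. So it is nonzero on some vector with all $\dot\eta_\theta>0$.

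Move a short distance along a curve with this tangent vector. The Hessian of $\E_\eta$ becomes nondegenerate on the sum of $\R w$ and a complement of its former kernel. We obtain a new frame, whose Hessian has the same nullity as that of $\E_\eta$. This nullity is smaller than before.

The new frame is regular. Indeed, the $n+1$ equations of each new node are controlled by its own weight and tensions. The correction needed there after a change of the old charges is $O(|\eta|)$, so it does not destroy the surjectivity for the old equations. This contradicts the choice of $z_0$.

We thus have a frame that is regular and nondegenerate. By regularity, after any small perturbation of its nodes we can restore criticality by a small change of $(q,m,T)$. Nondegeneracy persists, and for a generic perturbation no four nodes are coplanar.
\end{proof}

\section{Chains of charges}\label{sec:chain}

\begin{prop}\label{prop:chain}
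Let $n\ge5$. If there is a nondegenerate frame in which no four nodes are coplanar, then there is a stable vector of weights, with charges of both signs.
\end{prop}

\subsection{Estimates for a straight chain}

Fix $\tau,\kappa_0,\kappa_{N+1}>0$, independent of $N$. Put charges $\kappa_0$ and $\kappa_{N+1}$ at $x_0=0$ and $x_{N+1}=1$. Put equal charges $\kappa_j=\kappa$ at points $x_1<\dots<x_N$ between them. For $i\ne j$ let
\[
e_{ij}=\kappa_i\kappa_j|x_i-x_j|^{2-n},\qquad f_{ij}=\kappa_i\kappa_j|x_i-x_j|^{1-n},
\]
except that both are set to $0$ for the pair $\{0,N+1\}$.

The function $\sum_{i<j}e_{ij}$ of $(x_1,\dots,x_N)$ is strictly convex and blows up at collisions. We take its minimizer. The minimum increases continuously from $0$ to $\infty$ with $\kappa$, and we choose $\kappa$ so that it equals $\tau$. Set
\[
s_a=x_{a+1}-x_a,\qquad\mu_j=\sum_ie_{ij}\quad(0\le j\le N+1).
\]

\begin{lem}\label{lem:chain}
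Let $n\ge5$. As $N\to\infty$, with constants independent of $N$:
\begin{itemize}
\item[(i)] $N\kappa\le CN^{-1}$, $\ \mu_0+\mu_{N+1}\to0$, and $\sum_{j=1}^N\kappa\big(x_j^{1-n}+(1-x_j)^{1-n}\big)\le C$;
\item[(ii)] $s_a\le CN^{-5/6}$ for $1\le a<N$;
\item[(iii)] $e_{a,a+1}\ge cN^{-3/2}$ for $0\le a\le N$, and $e_{a,a+2}\ge cN^{-3/2}$ for $1\le a\le N-2$;
\item[(iv)] $\sum_{a=0}^Ns_a^2/e_{a,a+1}\le CN^{1/3}$.
\end{itemize}
\end{lem}

\begin{proof}
At the minimizer, $\sum_{i\le a<j}f_{ij}$ does not depend on $a$. Multiplying by $s_a$ and summing identifies its value:
\be\label{eq:cut}
\sum_{i\le a<j}f_{ij}=\tau,\qquad0\le a\le N.
\ee
The cases $a=0$ and $a=N$ give the last bound in (i).

Put $s=\kappa^{2/(n-1)}$. For $1\le a<N$ we have $f_{a,a+1}=(s/s_a)^{n-1}\le\tau$. So $s_a\ge cs$, and $s\le C/N$. Thus $N\kappa\le CN^{-(n-3)/2}$. Also $\mu_0=\sum_jf_{0j}x_j\le\tau r+CN\kappa r^{2-n}$ for every $r>0$, and likewise for $\mu_{N+1}$. This proves (i).

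Let $\tau_a=\sum_{1\le i\le a<j\le N}f_{ij}$, so that $\tau_0=\tau_N=0$. The equation for $x_a$ reads
\[
\tau_a-\tau_{a-1}=f_{0a}-f_{a,N+1},
\]
and the right side decreases with $a$. So $\tau_a$ is concave in $a$, and $\tau_b\le(1+|b-a|)\tau_a$ for $1\le a,b<N$.

Define $s_a^*$ by $\tau_a=(s/s_a^*)^{n-1}$. Since $f_{b,b+1}\le\tau_b$, we get $s_b\ge s_a^*(1+|b-a|)^{-1/(n-1)}$. Inserting this into the definition of $\tau_a$ gives
\[
1\le\sum_{l,l'\ge0}\Big(\frac{s_a}{s_a^*}+c\,l^{\frac{n-2}{n-1}}+c\,l'^{\frac{n-2}{n-1}}\Big)^{1-n}.
\]
The series converges because $n-2>2$, and it tends to $0$ as $s_a/s_a^*\to\infty$. Hence $s_a\le Cs_a^*$, that is,
\be\label{eq:nn}
f_{a,a+1}\ge c\tau_a,\qquad1\le a<N.
\ee

Let $r_0=C_0s^{\frac{n-3}{2(n-2)}}$ with $C_0$ large. Since the spacing is at least $cs$,
\[
\sum_{x_j\ge r_0}f_{0j}\le C\kappa s^{-1}r_0^{2-n}\le\tau/4,
\]
and the same holds at the other end. By \eqref{eq:cut}, $\tau_a\ge\tau/2$ whenever $x_{a+1}\ge r_0$ and $x_a\le1-r_0$. As $\tau_0=\tau_N=0$, this forces $x_1<r_0$ and $x_N>1-r_0$. By \eqref{eq:nn}, every link meeting $[r_0,1-r_0]$ has $f_{a,a+1}\ge c$, and so $s_a\le Cs$. In particular, $s$ is comparable to $1/N$.

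Next, $f_{01}\ge c\kappa r_0^{1-n}\ge cs/r_0$, while $f_{1,N+1}\le C\kappa$. So $\tau_1\ge cs/r_0$, and the same holds at the other end. By concavity and \eqref{eq:nn},
\[
f_{a,a+1}\ge cs/r_0\ge c\,s^{\frac{n-1}{2(n-2)}},\qquad0\le a\le N.
\]
For $1\le a<N$ this gives $s_a\le Cs^{1-\frac1{2(n-2)}}$, which implies (ii). It also gives $e_{a,a+1}\ge cs^{3/2}$ and $e_{a,a+2}\ge cs^{3/2}$ for pairs of interior points. At the ends, $e_{01}$ and $e_{N,N+1}$ are at least $c\kappa r_0^{2-n}\ge cs$. This proves (iii). Finally,
\[
\sum_a\frac{s_a^2}{e_{a,a+1}}=\sum_a\frac{s_a}{f_{a,a+1}}\le C\Big(1+\frac{r_0^2}s\Big)\le Cs^{-\frac1{n-2}},
\]
which gives (iv).
\end{proof}

\subsection{Replacing the edges}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
Let $z_0$ be the configuration of the frame, and let $z$ vary in an affine slice through $z_0$.

\step{Step 1. The enlarged configuration.}
For each edge $e=\{a,b\}$, choose a rotation $O_e$, depending smoothly on $z$, with $O_ee_1=(\xi_b-\xi_a)/L_e$. Add $N$ nodes at $\xi_a+L_eO_ey_j$, with charges $\sgn(q_a)L_e^{(n-2)/2}e^{\theta_j}$, for $1\le j\le N$. Set $y_0=0$ and $y_{N+1}=e_1$. Define $\theta_0$ and $\theta_{N+1}$ so that the same formula gives $q_a$ and $q_b$.

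Apply Lemma \ref{lem:chain} with $\tau=T_e/(n-2)$, and with $\kappa_0=e^{\theta_0}$ and $\kappa_{N+1}=e^{\theta_{N+1}}$ evaluated at $z_0$. Give the new nodes the weights $\mu_1,\dots,\mu_N$. Increase the weights of $a$ and $b$ by $\mu_0$ and $\mu_{N+1}$.

Do this for every edge, and call the resulting vector of weights $\hat m$. Since $\frac{n-2}2\sum_{j=0}^{N+1}\mu_j=T_e$, we have
\be\label{eq:split}
\Psi_{\hat m}=\E(z)+\sum_eF_e+\mathcal I,\qquad
F_e=-{\sum_{i<j}}'e^{\theta_i+\theta_j}|y_i-y_j|^{2-n}+\sum_{j=0}^{N+1}\mu_j\theta_j.
\ee
The prime omits the pair $(0,N+1)$. The term $\mathcal I$ collects the remaining interactions of the new nodes. These are through $H$ with their own chain and its two ends, and through $G$ with all other nodes.

The \emph{base point} is $z=z_0$, $y_j=x_je_1$, $e^{\theta_j}=\kappa$. There $F_e$ is critical in $y_1,\dots,y_N$ and in $\theta_0,\dots,\theta_{N+1}$. So the base point is critical for $\Psi^0:=\E+\sum_eF_e$.

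\step{Step 2. The Hessian of $\Psi^0$.}
Let $(v_j,\vartheta_j)$ be a variation of $(y_j,\theta_j)$, $1\le j\le N$, extended by zero to $j=0$ and $j=N+1$. For a tangent vector $\omega=(\dot z,v,\vartheta)$, set
\[
\|\omega\|^2=|\dot z|^2+\sum_e\sum_{i<j}e_{ij}\Big((\vartheta_i+\vartheta_j)^2+\frac{|v_i-v_j|^2}{|x_i-x_j|^2}\Big).
\]
Write $(v_j-v_i)/(x_j-x_i)=a_{ij}e_1+b_{ij}$ with $b_{ij}\perp e_1$. At the base point, the Hessian of $F_e$ in $(v,\vartheta)$ is
\[
\sum_{i<j}e_{ij}\Big\{-\big(\vartheta_i+\vartheta_j-(n-2)a_{ij}\big)^2-(n-2)a_{ij}^2+(n-2)|b_{ij}|^2\Big\}.
\]
It is the direct sum of a negative and a positive form, each uniformly comparable to the squared norm. Let $\mathcal H$ be the direct sum of these Hessians and of $\nabla^2\E(z_0)$ on the slice. Then $\|\mathcal H\omega\|_*\ge c\|\omega\|$, where $\|\cdot\|_*$ is the dual norm and $c$ is independent of $N$.

Let $\mathcal B$ be the ball of radius $\gamma N^{-3/4}$ about the base point, with $\gamma$ small. It lies in a slice of the enlarged configuration space. By Lemma \ref{lem:chain}(iii), on $\mathcal B$ each vector $y_{a+1}-y_a$ changes by at most $C\gamma$ times its length. The same is then true of every $y_j-y_i$. Each $\theta_j$ changes by at most $C\gamma$, as is seen from the three sums $\vartheta_i+\vartheta_{i'}$ in a triple of consecutive interior nodes. So on $\mathcal B$ the Hessian of $F_e$ in $(v,\vartheta)$ changes by $O(\gamma)$.

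The function $F_e$ depends on $z$ only through $\theta_0$ and $\theta_{N+1}$. By the Cauchy--Schwarz inequality, the Hessian terms involving $\dot z$ are $O(\sqrt{\mu_0+\mu_{N+1}})=o(1)$. Consequently,
\be\label{eq:hess}
\|\ud\Psi^0(\omega)-\mathcal H\omega\|_*\le(C\gamma+o(1))\|\omega\|\qquad\mbox{on }\mathcal B,
\ee
where we identify a point of $\mathcal B$ with its displacement $\omega$ from the base point.

\step{Step 3. The remaining interactions.}
No four nodes of $z_0$ are coplanar. So the segments of two edges meet only at a common end, at a positive angle, and no segment contains a third node.

On $\mathcal B$, each chain stays in cones of opening $C\gamma$ about its segment, with vertices at its ends. Suppose two chains share the end $\xi_a$, and let $x$ and $x'$ be nodes of the first and the second. Then $|x-x'|\ge c|x'-\xi_a|$. By the last bound in Lemma \ref{lem:chain}(i), the potential of the second chain and its gradient are bounded on the first. All other interactions in $\mathcal I$ have bounded kernels with bounded derivatives. It follows that, at every point of $\mathcal B$,
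\[
|\ud\mathcal I(\dot z,v,\vartheta)|\le C\sum_e\Big\{N\kappa\big(|\dot z|+\max_j|v_j|\big)+\kappa\sum_j|\vartheta_j|\Big\}.
\]
By Lemma \ref{lem:chain}(iv), $\max_j|v_j|\le CN^{1/6}\|(\dot z,v,\vartheta)\|$. Using consecutive triples again, the Cauchy--Schwarz inequality and Lemma \ref{lem:chain}(ii) give
\[
\kappa\sum_j|\vartheta_j|\le C\Big(\sum_{a=1}^{N-1}s_a^{n-2}\Big)^{1/2}\|(\dot z,v,\vartheta)\|\le CN^{-5/6}\|(\dot z,v,\vartheta)\|.
\]
Therefore $\|\ud\mathcal I\|_*\le CN^{-5/6}=o(N^{-3/4})$ on $\mathcal B$.

Fix $\gamma$ small and then $N$ large. By \eqref{eq:split} and \eqref{eq:hess},
\[
\|\ud\Psi_{\hat m}(\omega)-\mathcal H\omega\|_*<\|\mathcal H\omega\|_*\qquad\mbox{on }\pa\mathcal B.
\]
Hence the degree is $\pm1$, and $\hat m$ is stable.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:frame}, \ref{prop:nondeg}, \ref{prop:chain} and \ref{prop:red} show that (i) implies (iii). Clearly (iii) implies (ii).

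It remains to recall why (ii) implies (i). Let $u$ solve \eqref{eq:main} and let $X\in\cc$. Multiply the equation by $X\cdot\nabla u+\frac{n-2}{2n}(\dv X)u$ and integrate. Since $\dv X$ is affine, we obtain
\[
\frac12\int_{\pa\om}|\pa_\nu u|^2\,X\cdot\nu+\Big(\frac{n-2}{2n}-\frac1{p+1}\Big)\int_\om|u|^{p+1}\dv X\,\ud x=0.
\]
The coefficient in parentheses is positive for $p>p_*$. If $X$ is a Pohozaev field, it follows that $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) The average of a Pohozaev field over the group of coordinate reflections is again a Pohozaev field. The only elements of $\cc$ invariant under this group are the multiples of $x$. So a Pohozaev field exists if and only if $x\cdot\nu\ge0$ on $\pa\om$.

(b) Suppose that $X$ is a Pohozaev field. The flow $\varphi_t$ of $-X$ consists of M\"obius transformations. For $t\ge0$ it maps $\om$ into itself, with conformal factor at most $1$, and it strictly decreases the volume of $\om$. So this one-parameter group is not recurrent, and it leaves every compact subset of the M\"obius group.

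It follows that $\operatorname{diam}\varphi_t(K)\to0$ for each compact $K\subset\om$. Since $\pa\om$ is smooth, subsets of small diameter can be contracted in $\om$. Thus all homotopy groups of $\om$ vanish, and $\om$ is contractible.
\end{proof}

\end{document}
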